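# Nonradial entire Ginzburg–Landau solutions in every degree at least seven

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $-\Delta u=(1-|u|^2)u$ has a nonradial solution on $\mathbb R^2$ with finite potential energy in every degree $n\ge7$. For large $n$ it has at least $n^2/30$ geometrically distinct solutions of degree $n$. Each of our solutions has a central vortex of negative degree, surrounded by zeros arranged in regular polygons.

## 1. Introduction

We study maps $u:\mathbb R^2=\mathbb C\to\mathbb C$ satisfying
$$-\Delta u=(1-|u|^2)u,\qquad \int_{\mathbb R^2}(1-|u|^2)^2<\infty. \tag{1}$$
For entire solutions, the integral condition is equivalent to $|u|\to1$ at infinity [BMR, CWYY, LYYYZ]. Hence $u$ has a degree at infinity. In each degree $n\ge1$ there is a radial solution $U=f(r)e^{in\theta}$. We call two solutions *equivalent* if they differ by an isometry of the domain and an orthogonal map of the target.

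Brezis [B, Open Problem 2.4] asked whether every solution of degree $n\ge2$ is equivalent to $U$. The following is known.

- Solutions of degree $\pm1$ are radial (Mironescu [M]). So are stable solutions (Liu–Zhao [LZ]).
- Ovchinnikov and Sigal [OS] proposed nonradial solutions made of a central vortex and a polygon of vortices of the opposite sign. Their argument needs a certain coefficient to be nonzero, and Esposito [E] showed that it vanishes.
- Chen, Liu, Wei and Yang [CLWY] recently found the first counterexample. They obtain a nonradial solution for at least one of the degrees $8$ and $9$, without determining which. They expect further examples in higher degrees, subject to more spectral analysis.

To my knowledge, the question had not been decided in any specified degree $n\ge2$, and it was not known whether there are infinitely many inequivalent nonradial solutions.

**Theorem 1.**

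(a) For every $n\ge7$, problem (1) has a nonradial solution of degree $n$. Its symmetry group is exactly the dihedral group with $2n-4$ rotations, and $u(z)=\beta\bar z^{\,n-4}+O(|z|^{n-3})$ at the origin, with $\beta\neq0$.

(b) For all large $n$, problem (1) has at least $n^2/30$ pairwise inequivalent solutions of degree $n$. Each has an isolated zero of negative degree at its centre of symmetry.

Negative degrees follow by conjugation. The degrees $2,\dots,6$ remain open, and we do not determine the exact number of zeros.

**Method and credit.** The starting point is the construction of Gladiali and Yang [GY] for the Hénon problem, which follows Battaglia, Ianni and Pistoia [BIP]. They work in a dihedral class and surround a central bubble by a $k$-gon of bubbles of the opposite sign, encoded by $z^k-\rho^k$. The admissible $k$ lie between a threshold given by the balance of the configuration and a spectral threshold of the radial solution.

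The vortex analogue is the phase of $\bar z^{\,d}(z^k-\rho^k)$, which has degree $n=k-d$. We do not perturb this configuration. Instead we nest such polygons to build a sphere of maps with less energy than $U$. When the sphere has more dimensions than the instability of $U$ can account for, the symmetric mountain pass argument [AR] gives new solutions.

The topology of Ginzburg–Landau sublevel sets was used on bounded domains in [AB]. Our compactness proof uses the Hopf differential, as in [BBH], and a parity obstruction. A related obstruction appears in [CLWY]. The scalar reduction of the second variation is close to that of [DLMWY].

## 2. Setting

Write $\sigma=1-|u|^2$ and $e(u)=\frac12|\nabla u|^2+\frac14\sigma^2$. We use two classical results.

**Quantization** [BMR]. A solution of (1) of degree $q$ satisfies $|u|\le1$, $|u|\to1$ and $\int\sigma^2=2\pi q^2$. Outside a disc, $u=\rho e^{i(q\theta+\psi)}$ with $\nabla\rho,\nabla\psi\in L^2$. If $q=0$, then $u$ is constant.

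**The radial profile** [HH]. The function $f$ increases strictly from $0$ to $1$, and $f/r^n$ is smooth and positive at $0$. At infinity, $1-f^2=O(r^{-2})$ and $f'=O(r^{-3})$.

Put $t=\log r$ and $y=r^2f^2$, and write a dot for $\partial_t$. Then $\ddot f=(n^2-r^2+y)f$, and $r^2-y$ is bounded.

Fix an integer $j$ with $1\le j<n/2$ and set
$$d=n-2j,\qquad k=n+d,\qquad K=(n+k)^2-n^2 .$$
Call $u$ *symmetric* if $u(e^{2\pi i/k}z)=e^{2\pi in/k}u(z)$ and $u(\bar z)=\overline{u(z)}$. Equivalently,
$$u=\sum_{l\equiv n\ (\mathrm{mod}\ k)}u_l(r)e^{il\theta},\qquad u_l\ \text{real}.$$
All frequencies other than $n$ and $-d$ satisfy $|l|>n$. The involution $Tu(z)=e^{-i\pi n/k}u(e^{i\pi/k}z)$ fixes $U$, preserves the energy, and changes the sign of $u_{-d}$.

Let $\mathcal S$ be the set of symmetric solutions of (1) of degree $n$ that are positive far out on the positive real axis. For these solutions $\psi$ can be taken odd and $2\pi/k$-periodic in $\theta$. Hence $T\mathcal S=\mathcal S$.

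Define the bounded potential
$$V=d^2-r^2+y+\frac{Ky}{K+y}$$
and consider the following condition.

**(H$_\nu$)** There are $t_1,\dots,t_\nu$ and $\gamma>0$ such that $\int(\dot a^2+Va^2)\,dt\ge\gamma\int a^2dt$ for every $a\in H^1(\mathbb R)$ vanishing at all the $t_i$.

**Theorem 2.** If (H$_\nu$) holds with $\nu<j$, then $\mathcal S\setminus\{U\}$ contains at least $j-\nu$ pairwise inequivalent solutions.

We first describe these solutions. The *symmetry group* of $u$ consists of the isometries $A$ such that $u\circ A=O\circ u$ for some $O\in O(2)$.

**Lemma 3.** Let $u\in\mathcal S\setminus\{U\}$. Then $u=\beta(u)\bar z^{\,d}+O(|z|^{d+1})$ with $\beta(u)\in\mathbb R\setminus\{0\}$. The symmetry group of $u$ is the dihedral group $D_k$. The only elements of $\mathcal S$ equivalent to $u$ are $u$ and $Tu$.

*Proof.* The map $u$ is real analytic, and its lowest Taylor term is harmonic. By symmetry, either the first claim holds or $u=O(r^n)$. In the second case we use Mironescu's argument [M]. The quotient $w=u/f$ solves
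$$\ddot w+2(\dot f/f)\dot w+w_{\theta\theta}+n^2w+y(1-|w|^2)w=0 .$$
Therefore
$$\frac{d}{dt}\int\Big(|\dot w|^2-|w_\theta|^2+n^2|w|^2-\frac y2(1-|w|^2)^2\Big)d\theta=-\int\Big(\frac{4\dot f}{f}|\dot w|^2+\frac{\dot y}2(1-|w|^2)^2\Big)d\theta .$$
As $t\to-\infty$, $w$ tends in $C^1$ to a real multiple of $e^{in\theta}$, so the integral on the left tends to $0$. By quantization, it also tends to $0$ along a sequence $t\to+\infty$. Hence $\dot w=0$ and $|w|=1$. This gives $u=U$, a contradiction.

The symmetry group preserves the nonempty compact set $\{|u|\le\frac12\}$, so it fixes a point. That point is $0$, because the group contains $D_k$. Suppose it contains the rotation by $\vartheta$. The corresponding $O$ equals $e^{-id\vartheta}$ by the expansion at $0$. It equals $e^{in\vartheta}$ by averaging $\psi$ over a large circle. So $e^{ik\vartheta}=1$, and the group is $D_k$.

An equivalence between two such solutions normalizes $D_k$, so its isometry lies in $D_{2k}$. The degree and the sign normalization then leave only $u$ and $Tu$. ∎

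Let $X_R$ be the affine space of symmetric $u\in H^1(B_R)$ with $u=U$ on $\partial B_R$. We extend these maps by $U$ and put $J(u)=\int(e(u)-e(U))$.

Let $\varphi=u-U$ and $S=|u|^2-f^2$, and write $\langle\cdot\rangle$ for the angular mean. Expanding the energy and using the equation for $U$ gives
$$\frac{J(u)}\pi=\sum_l\int\big(\dot\varphi_l^2+(l^2-r^2+y)\varphi_l^2\big)dt+\frac12\int r^2\langle S^2\rangle dt. \tag{2}$$
The equation for $f$ gives, for $\phi\in H^1(\mathbb R)$,
$$\int\big(\dot\phi^2+(n^2-r^2+y)\phi^2\big)dt=\int f^2|\partial_t(\phi/f)|^2dt\ge0. \tag{3}$$
Thus, with $w=u/f$,
$$J(u)=\iint\Big(\frac{f^2}2\big(|\dot w|^2+|w_\theta|^2-n^2|w|^2\big)+\frac{r^2f^4}4(1-|w|^2)^2\Big)dt\,d\theta. \tag{4}$$

In Sections 3–5, constants may depend on $n$ and $j$, but not on $R$.

## 3. A barrier and a sphere of low energy

Put $m(t)=\sum_{l\ne n}u_l^2$ and $\mathfrak m(u)=\sup_t m(t)$. The frequency $0$ does not occur, so $\mathfrak m$ is continuous on $X_R$. It is also $T$-invariant.

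**Lemma 4.** Assume (H$_\nu$). There are $c,\delta>0$ such that $J(u)\ge c\,\mathfrak m(u)$ whenever $u\in X_R$, $\mathfrak m(u)\le\delta$, and $u_{-d}$ vanishes at $t_1,\dots,t_\nu$.

*Proof.* Let $a=u_{-d}$ and $b=u_{n+k}$. The Fourier coefficients of $S$ satisfy
$$S_0=u_n^2+m-f^2,\qquad |S_{\pm k}-u_n(a+b)|\le m .$$
Since $(a+b)^2\le2m$, we have
$$u_n^2(a+b)^2\ge f^2(a+b)^2-2m|S_0|-2m^2 .$$
For $0<\eta<1$ it follows that
$$\tfrac12\langle S^2\rangle\ge\tfrac12S_0^2+S_k^2\ge(1-\eta)f^2(a+b)^2-(4+\eta^{-1})m^2 .$$

In the last term of (2), first decrease the weight $r^2$ to $\min(r^2,\eta^{-1})$, and then insert this bound. Put $y_\eta=(1-\eta)f^2\min(r^2,\eta^{-1})$ and $K_\eta=(1-\eta)K$.

By (3), each mode $l\neq-d$ contributes at least $(l^2-n^2)\int\varphi_l^2$ to (2). For the mode $b$ this is $K\int b^2$, and
$$Kb^2+y_\eta(a+b)^2\ge\eta Kb^2+\frac{K_\eta y_\eta}{K_\eta+y_\eta}\,a^2 .$$
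As $\eta\to0$, the last fraction converges uniformly to $Ky/(K+y)$. Fix $\eta$ so that the error is at most $\gamma/2$. Then (H$_\nu$) gives
$$J\ge c_1\int m\,dt-C\int m^2dt .$$
For small $\delta$ we get $\int m\,dt\le CJ$.

Since $r^2-y$ is bounded, (2) and (3) now give $\sum_{l\ne n}\int\dot u_l^2\le CJ$. Finally,
$$\mathfrak m\le\sum_{l\neq n}\int(\dot u_l^2+u_l^2)\,dt\le CJ. \qquad ∎$$

Let $D=\{\xi\in\mathbb R^j:\sum|\xi_i|\le1\}$.

**Lemma 5.** For some $R_0$ there is a continuous map $\partial D\to X_{R_0}$, $\xi\mapsto u_\xi$, such that $u_{-\xi}=Tu_\xi$, $|u_\xi|\le1$ and $J(u_\xi)<0$.

*Proof.* We use the Hobby–Rice parametrization of the sphere [HR]. Let $\Lambda$ be large. Divide $[0,\Lambda]$ into consecutive intervals $I_i$ of lengths $\Lambda|\xi_i|$. On $I_i$ put
$$g(t)=\operatorname{sgn}(\xi_i)\min\{1,\tfrac k4\operatorname{dist}(t,\partial I_i)\}.$$
For $0\le t\le\Lambda$ define
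$$W=1-|g|+ge^{-ik\theta},\qquad u_\xi=U\,\frac{W}{\max(|W|,e^{-t})},$$
and set $u_\xi=U$ elsewhere. These maps are symmetric and depend continuously on $\xi$ in $H^1$. They satisfy $|u_\xi|\le1$ and $u_{-\xi}=Tu_\xi$. We estimate (4) with constants independent of $\xi$ and $\Lambda$.

There are at most $2j$ *ramps*, that is, maximal subintervals of the $I_i$ on which $g$ is affine and nonconstant. Each has length at most $4/k$. On the rest of $[0,\Lambda]$ we have $w=\pm e^{-id\theta}$. Since $n^2-d^2=2jk$, this part contributes at most $-2\pi jk\Lambda+C$.

Up to an isometry of the $(t,\theta)$-cylinder, $W$ on a ramp is a restriction of one fixed smooth map, given by $g=kt/4$ on $[0,4/k]$. This model has $k$ zeros, located where $g=\frac12$ and $e^{-ik\theta}=-1$. At each of them $\dot W=-k/2$ and $W_\theta=ik/2$, so the differential is a similarity. At distance $\ell$ from the nearest zero we therefore have
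$$|W|\ge\ell/C,\qquad |\nabla_{t,\theta}(W/|W|)|\le\ell^{-1}+C .$$

Let $t_*$ be the right endpoint of the ramp. Where $\ell\ge Ce^{-t_*}$ we have $|w|=1$ and $|\nabla_{t,\theta}w|\le\ell^{-1}+C$. Elsewhere $|\nabla_{t,\theta}w|\le Ce^{t_*}$. So the ramp contributes at most $\pi kt_*+C$.

The first ramp has $t_*\le4/k$, and the others have $t_*\le\Lambda$. Hence
$$J(u_\xi)\le(2j-1)\pi k\Lambda-2\pi jk\Lambda+C=-\pi k\Lambda+C .$$
Take $\Lambda$ large and $R_0=e^\Lambda$. ∎

## 4. Compactness

We begin with an exterior estimate. Suppose that $u\in X_R$ is smooth and $\frac12\le|u|\le1$ on $A=B_R\setminus B_L$. On $A$ write $u=\rho e^{i(n\theta+\psi)}$, with $\psi$ odd in $\theta$ and zero on $\partial B_R$. Put
$$\mathcal D_L(u)=\int_A\big(|\nabla\rho|^2+|\nabla\psi|^2+\sigma^2\big).$$
We have
$$e(u)=\tfrac12|\nabla\rho|^2+\tfrac12\rho^2|\nabla\psi|^2+\tfrac14\sigma^2+(1-\sigma)\Big(\frac{n^2}{2r^2}+\frac{n\psi_\theta}{r^2}\Big).$$
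Also $e(U)=n^2/(2r^2)+O(r^{-4})$ and $\int\psi_\theta\,d\theta=0$. For $L\ge16n$, Young's inequality gives
$$\tfrac1{16}\mathcal D_L(u)-CL^{-2}\le\int_A(e(u)-e(U))\le\mathcal D_L(u)+CL^{-2}. \tag{5}$$
The same computation shows that $J(u):=\lim_{L\to\infty}\int_{B_L}(e(u)-e(U))$ exists for every $u\in\mathcal S$.

**Proposition 6.** Let $R_i\to\infty$. Let $u_i\in X_{R_i}$ solve the equation in $B_{R_i}$, with $|u_i|\le1$ and $0\le J(u_i)\le M$. Then a subsequence converges locally smoothly to some $u_\infty\in\mathcal S$, and
$$\big\||u_i|-|u_\infty|\big\|_{L^\infty(B_{R_i})}\to0,\qquad J(u_i)\to J(u_\infty).$$

*Proof.* We often omit the index $i$. Norms are taken on $B_R$. Elliptic estimates bound all derivatives of $u$ uniformly up to the boundary.

*Step 1: basic bounds.* Pohozaev's identity reads
$$\int_{B_R}\sigma^2+R\int_{\partial B_R}|u_r|^2=R\int_{\partial B_R}\Big(\frac{|u_\theta|^2}{R^2}+\frac{\sigma^2}2\Big)=2\pi n^2+o(1). \tag{6}$$
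The function $\varphi=u-U$ vanishes on the boundary of a convex domain. Hence $\|D^2\varphi\|_2\le\|\Delta\varphi\|_2\le C$. Integration by parts gives $\|\nabla\varphi\|_4^2\le C\|\varphi\|_\infty\|D^2\varphi\|_2$, so $\|\nabla u\|_4\le C$.

Next,
$$-\Delta\sigma+2\sigma=2|\nabla u|^2+2\sigma^2, \tag{7}$$
and on $\partial B_R$ the function $\sigma$ equals a constant $\sigma_R=O(R^{-2})$. The right side of (7) is bounded in $L^2$. Testing with $\sigma-\sigma_R$ gives $\|\nabla\sigma\|_2\le C$.

*Step 2: the Hopf differential.* Let $\omega=|\partial_1u|^2-|\partial_2u|^2-2i\,\partial_1u\cdot\partial_2u$. The equation gives $\partial_{\bar z}\omega=\partial_zF$, where $F=\frac12(\sigma^2-\sigma_R^2)$. Extend $F$ by zero. By Step 1, $\|\nabla F\|_1\le C$.

Take $\chi\in C_c^\infty(B_1)$ equal to $1$ near $0$. The Cauchy–Pompeiu formula gives
$$\omega=\frac1{2\pi i}\oint_{\partial B_R}\frac{\omega(\zeta)\,d\zeta}{\zeta-z}+\frac{\chi}{\pi z}*\partial_zF+\partial_z\Big(\frac{1-\chi}{\pi z}\Big)*F .$$
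By (6), $\int_{\partial B_R}|\omega|\le C/R$. So the first two terms are bounded in $L^1\cap L^{3/2}$. The last kernel is bounded and equals $-1/(\pi z^2)$ for $|z|\ge1$. Consequently
$$\|\omega\|_1\le\log R\int\sigma^2+C,\qquad\|\omega\|_{3/2}\le C .$$

Where $\rho=|u|\ge\frac12$, the polar form of $u$ gives $|\nabla u|^2\le|\omega|+2|\nabla\rho|^2$. Where $\rho<\frac12$, we have $|\nabla u|^2\le C\sigma^2$. So everywhere
$$|\nabla u|^2\le|\omega|+C(|\nabla\sigma|^2+\sigma^2),$$
and the last term is bounded in $L^1\cap L^\infty$.

This has two consequences. First, $J\ge0$ implies $\int|\nabla u|^2\ge2\pi n^2\log R-C$, so $\int\sigma^2\ge2\pi n^2-o(1)$. Second, the right side of (7) is bounded in $L^{3/2}$. By the maximum principle, $\sigma-\sigma_R$ is at most the convolution of that right side with the fundamental solution of $-\Delta+2$, which is integrable. Together with (6), we obtain
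$$\int\sigma^2\to2\pi n^2,\qquad\|\sigma\|_{3/2}\le C. \tag{8}$$

*Step 3: no vortex escapes.* Suppose $\sigma_i(x_i)\ge c>0$. Then $\operatorname{dist}(x_i,\partial B_{R_i})\to\infty$. Indeed, otherwise a limit of translates solves the equation on a half-plane. Its boundary value is a constant of modulus one, and its normal derivative vanishes by (6). Extended by that constant, it is an entire solution. By analyticity it is constant, a contradiction.

So a subsequence of $u_i(x_i+\cdot)$ converges to a nonconstant solution of (1). By quantization, this limit carries at least $2\pi$ of $\int\sigma_i^2$.

Start with $x_i=0$, where $u_i$ vanishes by symmetry. As long as possible, add a sequence of this kind that diverges from those already chosen, together with its rotations by multiples of $2\pi/k$. By (6), the process stops. Outside the discs of radius $L$ about the chosen points, $\sup\sigma_i\to0$ as $i\to\infty$ and then $L\to\infty$. By the $L^{3/2}$ bound, the integral of $\sigma_i^2$ over this outer region also tends to zero.

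Let $q_0$ be the degree of the limit at the origin. Let $q_1,\dots,q_p\neq0$ be the degrees of the other limits, one for each orbit of $k$ points. Put $m_1=\sum_{a\ge1}q_a$ and $m_2=\sum_{a\ge1}q_a^2$. Additivity of the degree, quantization and (8) give
$$n=q_0+km_1,\qquad n^2=q_0^2+km_2 .$$
Hence $m_2=m_1(2n-km_1)$. If $p\ge1$, this forces $0<m_1<2n/k<2$. Then $m_1=1$ and $m_2=2n-k=2j$. This is impossible, because $m_1\equiv m_2\pmod2$.

Thus $p=0$, and $|u_i|\ge\frac12$ outside a fixed disc $B_{L_1}$. The local limit $u_\infty$ belongs to $\mathcal S$, and the moduli converge uniformly.

*Step 4: convergence of the energy.* For $L\ge L_1$ let $I(L)=\int_{B_R\setminus B_L}|\nabla\psi|^2$. Testing $\operatorname{div}(\rho^2\nabla(n\theta+\psi))=0$ with $\psi$ gives
$$\int_{B_R\setminus B_L}\rho^2|\nabla\psi|^2=-\int_{\partial B_L}\rho^2\psi\psi_r+n\int_{B_R\setminus B_L}\frac{\sigma\psi_\theta}{r^2}.$$
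Since $\psi$ is odd, Wirtinger's inequality yields $\frac14I\le-LI'+CL^{-1}I^{1/2}$. Therefore $I\le-8LI'+CL^{-2}$. At $L=L_1$, this and the gradient bound give $I(L_1)\le C$. Integrating, we get $I(L)\le CL^{-1/8}$.

Testing (7) with a cutoff times $\sigma-\sigma_R$ gives
$$\int_{B_R\setminus B_{L+1}}|\nabla\sigma|^2\le C\|\sigma-\sigma_R\|_{L^2(B_R\setminus B_L)} .$$
With Step 3, we conclude that $\lim_{L\to\infty}\limsup_i\mathcal D_L(u_i)=0$. Now (5) gives $J(u_i)\to J(u_\infty)$. ∎

## 5. Proof of Theorem 2

We use the Krasnoselskii genus of compact symmetric subsets of $\mathbb R^j\setminus\{0\}$; see [R, Ch. 7]. It is monotone and subadditive, and a small closed neighbourhood of a set has the same genus as the set. The boundary of a bounded symmetric neighbourhood of $0$ has genus $j$. Passing to the zero set of an odd continuous map into $\mathbb R^\nu$ lowers the genus by at most $\nu$.

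We also use the heat flow $\partial_su=\Delta u+\sigma u$ on $\{u\in X_R:|u|\le1\}$. It is a global continuous semiflow that fixes $U$ and commutes with $T$. It satisfies $\frac d{ds}J=-\|\partial_su\|_2^2$. For $s\ge1$, parabolic estimates bound all derivatives independently of $R$. Each orbit converges smoothly, along a sequence of times, to a stationary solution.

**Existence.** Define $\Phi_0(\lambda\xi)=U+\lambda(u_\xi-U)$ for $\xi\in\partial D$ and $0\le\lambda\le1$. Let $M=\max_DJ\circ\Phi_0$. For $R\ge R_0$, let $\Phi_s$ be the image of $\Phi_0$ under the flow in $B_R$. For $b>0$ define the compact symmetric set
$$A_b=\{\xi\in D:\ J(\Phi_s(\xi))\ge b\ \text{ for all }s\ge0\}.$$
Let $\alpha=c\delta$, with $c$ and $\delta$ from Lemma 4. We claim that
$$\operatorname{gen}A_\alpha\ge j-\nu. \tag{9}$$

Fix $s$. The set $O=\{\xi\in\operatorname{int}D:\mathfrak m(\Phi_s(\xi))<\delta\}$ is a symmetric neighbourhood of $0$. The values of the coefficient $(\Phi_s(\xi))_{-d}$ at $t_1,\dots,t_\nu$ are odd in $\xi$. So they all vanish on a compact set $Z\subset\partial O$ of genus at least $j-\nu$.

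On $Z$, Lemma 4 gives $J\circ\Phi_s\ge0$. By Lemma 5, $Z$ does not meet $\partial D$. Hence $\mathfrak m\circ\Phi_s=\delta$ and $J\circ\Phi_s\ge\alpha$ on $Z$. The compact sets $\{J\circ\Phi_s\ge\alpha\}$ decrease to $A_\alpha$, and (9) follows.

In particular, for each $R\ge R_0$ there is a stationary solution with $\alpha\le J\le M$. Proposition 6 gives $u\in\mathcal S$ with $J(u)\ge\alpha$. Since $J(U)=0$, we have $u\neq U$.

**Multiplicity.** If $\mathcal S$ is infinite, Lemma 3 finishes the proof. Assume that it is finite, and put
$$\operatorname{dist}(u,w)=\|u-w\|_{L^\infty(B_1)}+\big\||u|-|w|\big\|_{L^\infty(B_R)} .$$
By analyticity, we can fix $\eta\in(0,\frac14)$ such that distinct elements of $\mathcal S$ differ by more than $2\eta$ in $L^\infty(B_1)$.

*Claim.* There is $\varepsilon>0$ such that the following holds for all large $R$. If an orbit stays in $\{0\le J\le M\}$ and loses at most $2\varepsilon$ of energy after a time $s\ge1$, then $\operatorname{dist}(u(s),\mathcal S)<\eta$.

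Suppose not. Then there are $R_i\to\infty$, orbits, and times $s_i\ge1$ at which the distance is at least $\eta$, while the later energy loss tends to zero. By Proposition 6, for large $i$ the orbit later comes to distance less than $\eta$ from $\mathcal S$. After increasing $s_i$, the map $v_i$ at time $s_i$ has distance exactly $\eta$.

Then $|v_i|\ge\frac12$ outside a fixed disc $B_L$, and (5) gives $\mathcal D_L(v_i)\le C$. The vanishing energy loss and the parabolic estimates show that $\Delta v_i+(1-|v_i|^2)v_i\to0$ uniformly. So a subsequence converges locally to some $w\in\mathcal S$.

Now let $x_i\in B_{R_i}$ with $|x_i|\to\infty$. Any limit of $v_i(x_i+\cdot)$ is a solution $\rho e^{i\psi}$ on the plane or a half-plane, with $\frac12\le\rho\le1$ and $\nabla\psi\in L^2$. On the boundary, if there is one, $\rho=1$ and $\psi$ is constant. Caccioppoli's and Poincaré's inequalities for $\operatorname{div}(\rho^2\nabla\psi)=0$ give
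$$\int_{B_\ell}|\nabla\psi|^2\le C\int_{B_{2\ell}\setminus B_\ell}|\nabla\psi|^2\to0\qquad(\ell\to\infty).$$
So $\psi$ is constant. Then $\Delta(1-\rho)\ge\frac34(1-\rho)$, and the maximum principle gives $\rho\equiv1$. Hence $\operatorname{dist}(v_i,w)\to0$. This contradiction proves the claim.

Let $c_1<\dots<c_N$ be the values of $J$ on $\mathcal S$ that are at least $\alpha$. Decrease $\varepsilon$ so that the intervals $[c_i-\varepsilon,c_i+\varepsilon]$ are disjoint and lie in $(0,\infty)$. Fix $R$ large. By Proposition 6, every stationary solution with $|u|\le1$ and $\alpha\le J\le M$ satisfies $|J-c_i|<\varepsilon$ for some $i$. It also lies at distance less than $\eta$ from $\mathcal S\setminus\{U\}$.

Put $A^i=A_\alpha\cap A_{c_i-\varepsilon}$ and $A^{N+1}=\emptyset$, so that $A^1=A_\alpha$. Choose an open symmetric neighbourhood of $A^{i+1}$ whose closure has the same genus. Let $B$ be the part of $A^i$ outside this neighbourhood. It is compact, so there is one time $s\ge1$ such that $J\circ\Phi_s<c_i+\varepsilon$ on $B$.

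By the claim, for $\xi\in B$ the orbit stays from time $s$ on at distance less than $\eta$ from a single element $w_\xi\in\mathcal S$. Its stationary limit shows that $w_\xi\ne U$. The map $\xi\mapsto w_\xi$ is locally constant, and $w_{-\xi}=Tw_\xi$. By Lemma 3, $\xi\mapsto\beta(w_\xi)$ is odd, continuous and nowhere zero. Thus $\operatorname{gen}B\le1$, and
$$\operatorname{gen}A^i\le\operatorname{gen}A^{i+1}+1 .$$
By (9), $N\ge j-\nu$. By Lemma 3, elements of $\mathcal S$ with different values of $J$ are inequivalent. ∎

## 6. Proof of Theorem 1(a)

Let $n\ge7$ and $j=2$. Then $d=n-4$ and $K=8(n-1)(n-2)$. By Theorem 2 and Lemma 3, it suffices to prove (H$_1$).

All decimals below are exact. Each polynomial bound is obtained by multiplying out and rounding coefficients in the safe direction.

Put
$$\epsilon=\Big(\frac4{n^2-1}\Big)^{1/3}<.44,\qquad\lambda=\frac4{\epsilon^2},\qquad r^2=n^2-1+\lambda x,\qquad y=\lambda Z(x)^2,\quad Z>0 .$$
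Then $\partial_t=\sqrt\lambda\,(1+\epsilon x)\partial_x$, and the equation for $f$ becomes
$$(1+\epsilon x)^2Z''=Z(Z^2-x),\qquad x>-1/\epsilon. \tag{10}$$
The potential becomes
$$\frac V\lambda=G-\mu+\frac{\epsilon^2}4,\qquad G=Z^2+\frac{Z^2}{1+\kappa Z^2}-x, \tag{11}$$
where
$$\mu=2\epsilon^2(n-2),\qquad\kappa=\frac\lambda K=\frac{(n+1)\epsilon}{8(n-2)}\le\frac\epsilon5<.0875 .$$

### Step 1. A subsolution for all $n\ge7$

Define $\underline Z$ by the table below, and by $0$ for $x<-v_0$. Here $v_0<1.6$ is the first positive zero of the first polynomial, and $x_*=2.3-1.4355^2\in(.2393,.24)$.

| Range | Variable | $\underline Z$ |
|---|---|---|
| $[-v_0,0]$ | $x=-v$ | $.442-.455v+.05v^2+.038v^3$ |
| $[0,.8]$ | $x=.8v$ | $.442+.364v+.028v^2-.015v^3$ |
| $[.8,2.3]$ | $x=.8+1.5v$ | $.819+.7035v-.065v^2-.035v^3+.013v^4$ |
| $[2.3,\infty)$ | | $\sqrt{x-x_*}$ |

This function is continuous, and its derivative never jumps downward. Let
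$$\mathcal R_\epsilon=10^3\big[(1+\epsilon x)^2\underline Z''-\underline Z(\underline Z^2-x)\big],$$
with derivatives taken in $x$. We show that $\mathcal R_\epsilon\ge0$ on each piece. By the signs of $x$ and $\underline Z''$, it suffices to check $\epsilon=.44$, and also $\epsilon=0$ on the second piece.

*First piece.* Here $\underline Z^2-x\le.196+.598v+.252v^2$. Hence
$$\begin{aligned}\mathcal R_{.44}&\ge13.3-35.2v-30.4v^2+121v^3-36v^4-10v^5\\&=.6625+4.025(v-\tfrac12)+(v-\tfrac12)^2(58.6+77.5v-46v^2-10v^3).\end{aligned}$$
The last factor is concave and exceeds $23$ on $[0,1.6]$, so this is positive.

*Second piece.* Here $\underline Z^2-x\le.196-.478v+.159v^2$. Hence
$$\mathcal R_0\ge.8-.7v+98v^2-42v^3-12v^4>0,$$
$$\mathcal R_{.44}\ge.8+60.9v+10v^2-59v^3-11.7v^4>0 .$$

*Third piece.* The terms of degree at least $7$ have a nonnegative sum, and
$$\mathcal R_{.44}\ge.2+v\,(101.9-147v-96v^2+169v^3+6v^4-28v^5).$$
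Dividing by $(v-.8)^2$ shows that the bracket is at least $2.6-21.2|v-.8|+128(v-.8)^2$, which is positive.

*Last piece.* The condition is $1+.44x\le2\sqrt{x_*}\,(x-x_*)$. It holds for $x\ge2.3$.

The ratio $\underline Z/Z$ vanishes for $x\le-v_0$ and tends to $1$ at infinity. It cannot have a maximum at a strictly convex corner. At any other positive maximum, $\underline Z''/\underline Z\le Z''/Z$ on each side, so (10) gives $\underline Z\le Z$ there. Therefore $Z\ge\underline Z$ everywhere.

### Step 2. A lower bound for $G$

For $\xi\ge0$ define
$$\underline G(\xi,\kappa)=\begin{cases}.3834-.31992\xi+.43848\xi^2-.072\xi^3+.0036\xi^4,&\xi<2.65,\\[1mm] \dfrac{\xi-.59}{1+\kappa(\xi-.59)}-.24,&\xi\ge2.65.\end{cases}$$
We claim that
$$G(x)\ge\underline G(x+.35,\kappa)\qquad\text{for }x\ge-.35. \tag{12}$$
If $Z^2\ge Y\ge0$, then $G\ge2Y-x-\frac{.0875\,Y^2}{1+.0875\,Y}$. We apply this on each piece, in the variables of the table.

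- On $[-.35,0]$, take $Y=.195-.403v$. Then $G\ge1.98Y+v\ge.386>\underline G$.
- On $[0,.8]$, take $Y=.195+.321v+.154v^2$ and use $G\ge2Y-x-.0875Y^2$. This gives
$$10^3(G-\underline G)\ge64-138v+59v^2+22v^3 .$$
The right side is convex, and its tangent at $v=.8$ is positive on $[0,1]$.
- On $[.8,2.3)$, take $Y=.67+1.152v+.388v^2-.156v^3$ and use $G\ge2Y-x-.083Y^2$. This gives
$$10^3(G-\underline G)\ge10+38v+130v^2-183v^3+8v^5\ge v^2(178-183v+8v^3)\ge0 .$$
- On $[2.3,\infty)$, (12) follows directly from $Z^2\ge x-.24$.

### Step 3. A Riccati inequality

Let $g(\xi)=.6\xi-.06\xi^2$ for $0\le\xi<2.65$, and $g(\xi)=3\xi/(\xi+4.15)$ for $\xi\ge2.65$. Its jump at $2.65$ is upward. Put $P=g'+2g/\xi$ and $Q=(\xi g)'$.

On the first interval, $P=1.8-.24\xi$ and $Q=1.2\xi-.18\xi^2$. On the second, with $z=4.15/(\xi+4.15)$,
$$P=\tfrac3{4.15}(z^2+2z),\qquad Q=3(1-z^2).$$
So $P\ge0$ and $0\le Q\le3$. We have
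$$.847P+.436Q-g^2\ge1.908-\underline G(\xi,.0875). \tag{13}$$
For $\xi<2.65$ this is an identity. For $\xi=2.65+w$ with $w\ge0$, multiply the difference of the two sides by $(6.8+w)^2(1.18025+.0875w)$. The result is at least $1.4+3.5w-.69w^2+.139w^3$, which is positive.

To treat all $n$ at once, we also need a shifted version. For $0\le h\le.35$,
$$\underline G(\xi+h,\,.0875-\tfrac h{15})-\underline G(\xi,.0875)\ge h\,\Xi(\xi),\qquad\Xi=\tfrac13(Q+1)-.436P. \tag{14}$$
To prove this, differentiate the left side in $h$. The jump at $\xi+h=2.65$ is upward. Beyond the jump, put $Y=\xi+h-.59$. By Cauchy–Schwarz, the derivative there is at least
$$\frac{1+Y^2/15}{(1+.0875Y)^2}\ge\frac1{1+15(.0875)^2}>.89 .$$
There are three cases.

- On $[0,2.65)$, $\Xi$ is increasing and less than $.47$. Also $\partial_\xi\underline G-\Xi\ge.13+.372\xi-.156\xi^2>0$ there.
- For $2.65\le\xi\le6.2$, we have $z\ge.4$, so $\Xi<.88$.
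- For $\xi\ge6.2$, we have $Y\ge5.61$. The first fraction above then exceeds $\frac43$, and $\Xi\le\frac43$.

In each case the derivative is at least $\Xi(\xi)$, which proves (14).

### Step 4. Verification of (H$_1$)

Let $\bar\epsilon=12^{-1/3}\in(.436,.437)$, which is the value of $\epsilon$ for $n=7$. Put
$$\vartheta=\bar\epsilon-\epsilon,\qquad h=\min(3\vartheta,.35),\qquad x_1=h-.35\le0 .$$
Let $r_1=e^{t_1}$ be the radius corresponding to $x_1$. Then $\kappa\le\epsilon/5\le.0875-h/15$. Moreover,
$$\mu+3\vartheta-h<1.908+h/3. \tag{15}$$
For $n=7$ this says $10\cdot12^{-2/3}<1.908$, which is true. For $n\ge8$ we have $\epsilon<.4$, $h>.11$ and $n<2\epsilon^{-3/2}+.075$. Hence
$$\mu<4\sqrt\epsilon-3.85\epsilon^2\le\min(1.92,\ 1.05+3\epsilon),$$
where the last bound comes from the tangents at $\epsilon=.4$ and $\epsilon=.2$. The first entry of the minimum gives (15) when $h=3\vartheta$. The second gives it when $h=.35$.

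*The interval $t<t_1$.* Let $\zeta_d$ be the first positive zero of the Bessel function $J_d$. We check that $r_1<\zeta_d$.

For $n=7,8,9,10$, the radius $r_1$ is less than $6.38,\ 7.58,\ 8.77,\ 9.93$ respectively. These numbers are below the tabulated values of $\zeta_3,\dots,\zeta_6$.

For $n\ge11$ we have $r_1<n=d+4<\zeta_d$. Indeed, $\zeta_7,\dots,\zeta_{10}$ exceed $11.08,\ 12.22,\ 13.35,\ 14.47$. For $d\ge11$ we use $\zeta_d>d+1.855\,d^{1/3}$ from [QW].

Since $V\ge d^2-r^2$, the variational characterization of $\zeta_d$ gives, when $a(t_1)=0$,
$$\int_{-\infty}^{t_1}(\dot a^2+Va^2)\,dt\ge\Big(1-\frac{r_1^2}{\zeta_d^2}\Big)d^2\int_{-\infty}^{t_1}a^2\,dt .$$

*The interval $t>t_1$.* Put $\xi=x-x_1$ and
$$H=g(\xi)-\frac{1+\epsilon x}{\xi}+\frac\epsilon2 .$$
Away from the jump, direct calculation gives
$$(1+\epsilon x)H'-H^2+\frac{\epsilon^2}4=(1+\epsilon x_1)P+\epsilon Q-g^2=:\Lambda .$$
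We have $1+\epsilon x_1\ge.847+.436h$. Since $0\le Q\le3$, we also have
$$\epsilon Q\ge.436Q-\tfrac h3Q-(3\vartheta-h).$$
Let $\gamma_0>0$ be the gap in (15). Then (13), (15), (14) and (12) give
$$\Lambda-\mu-\gamma_0\ \ge\ -\underline G(\xi,.0875)-h\,\Xi\ \ge\ -\underline G(\xi+h,\,.0875-\tfrac h{15})\ \ge\ -G(x).$$

By (11), the function $\tilde H=\sqrt\lambda\,H$ satisfies $\partial_t\tilde H-\tilde H^2+V\ge\lambda\gamma_0$. This holds in the sense of distributions, because the jump is upward. For $a\in C_c^\infty(t_1,\infty)$, expanding $\int(\dot a+\tilde Ha)^2\ge0$ yields
$$\int(\dot a^2+Va^2)\,dt\ge\lambda\gamma_0\int a^2dt .$$
By density this holds on $H^1_0(t_1,\infty)$. This proves (H$_1$), and with it Theorem 1(a). ∎

## 7. Proof of Theorem 1(b)

Now let $j$ be arbitrary, and put $\delta=d/n$. Step 1 of Section 6 does not involve $j$. It gives $y\ge(r^2-n^2)_+-3\lambda$, where $\lambda=O(n^{4/3})$.

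We have $K\ge3n^2$. The function $y+Ky/(K+y)$ is increasing in $y$ and in $K$, and it is $2$-Lipschitz in $y\ge0$. Hence, uniformly in $r$ and $j$,
$$1-V\le n^2\big(\Omega(r/n)-\delta^2+o(1)\big),\qquad\Omega(\varrho)=\begin{cases}\varrho^2,&\varrho\le1,\\[1mm] \dfrac{5-2\varrho^2}{\varrho^2+2},&\varrho\ge1.\end{cases}$$

Fix $\delta_0>0$ and let $\delta\ge\delta_0$. For large $n$, we have $V\ge1$ when $\log(r/n)$ lies outside a fixed compact interval. Partition that interval into short subintervals. On each one, mark the endpoints and enough equally spaced points to make the spacing at most $\pi/\sqrt{\max(1-V)_+}$.

Wirtinger's inequality between consecutive marked points gives (H$_\nu$) with $\gamma=1$, where $\nu$ is the number of marked points. Letting $n\to\infty$ and then refining the partition, we may take
$$\nu\le\frac n\pi\int_0^\infty(\Omega(\varrho)-\delta^2)_+^{1/2}\,\frac{d\varrho}\varrho+o(n),$$
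uniformly for $\delta\in[\delta_0,1]$.

By Lemma 3, different values of $j$ give different symmetry groups, and hence inequivalent solutions. We have $j=n(1-\delta)/2$, and the admissible values of $\delta$ have spacing $2/n$.

Let $N(n)$ be the number of inequivalent solutions in the sets $\mathcal S\setminus\{U\}$, over all $j$. Sum the bound $j-\nu$ of Theorem 2 over $\delta\geq\delta_0$, and then let $\delta_0\to0$. This gives
$$\begin{aligned}\liminf_{n\to\infty}\frac{N(n)}{n^2}&\ge\frac12\int_0^1\Big(\frac{1-\delta}2-\frac1\pi\int_0^\infty(\Omega-\delta^2)_+^{1/2}\frac{d\varrho}\varrho\Big)d\delta\\&=\frac18\Big(1-\int_0^\infty\Omega_+\frac{d\varrho}\varrho\Big)\\&=\frac18\Big(\frac12-\frac54\log\frac52+\frac94\log\frac32\Big)=0.03336\ldots>\frac1{30}.\end{aligned}$$
By Lemma 3, each of these solutions has an isolated zero of degree $-d<0$ at the origin. ∎
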